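\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title[Type II blow-up at a vortex]{Smooth Type II blow-up at a vortex for the three-dimensional energy-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44 (primary), 35Q55, 35B33}

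\begin{abstract}
The known finite-time type II blow-up solutions of the focusing quintic Schr\"odinger equation on $\R^3$ all concentrate the ground state. We show that an excited state can be the bubble. For every integer $k\ge1$, we construct a solution with Schwartz initial data which concentrates the stationary vortex of winding number one at the scale $\la(t)=(T-t)^{2k}$. We also prove that the vortices of winding number $m\ge2$ cannot concentrate in finite time within their symmetry class if the asymptotic profile lies in $H^4$.

The construction combines a profile that is accurate to infinite order with an energy estimate that loses only a power of $T-t$. The estimate needs no information on embedded eigenvalues. Its main ingredient is a multiscale correction of the energy, which compensates for the slow decay of the zero modes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
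\tableofcontents

\section{Introduction}

This paper concerns singularities of the focusing energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^4u=0,\qquad (t,x)\in\R\times\R^3.
\end{equation}
The equation is locally well-posed in $\dot H^1$ \cite{CW}. Its flow preserves the energy
\[
E(u)=\frac12\int|\nabla u|^2dx-\frac16\int|u|^6dx
\]
and, when it is finite, the mass $\|u\|_{L^2}^2$. Scaling and phase rotation act on data by
\[
f_{\la,\gamma}(x)\coloneqq\la^{-\frac12}e^{i\gamma}f(x/\la),\qquad f_\la\coloneqq f_{\la,0},
\]
and leave both $E$ and the $\dot H^1$ norm unchanged. A solution which blows up while staying bounded in $\dot H^1$ is said to be of \emph{type II}. Such a singularity is expected to form by the concentration of \emph{bubbles}, that is, of rescaled nonzero solutions of
\begin{equation}\label{stat}
-\Delta Q=|Q|^4Q,\qquad Q\in\dot H^1(\R^3;\mathbb C).
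\end{equation}
For the energy-critical wave equation, the corresponding statement is known along a sequence of times \cite{DJKM}.

The solution of \eqref{stat} with least energy is the ground state $W=(1+|x|^2/3)^{-1/2}$. It determines the scattering threshold \cite{KM,DM}, and its concentration has been studied in detail. Ortoleva and Perelman \cite{OP} concentrated $W$ in infinite time. Schmid \cite{Schmid} obtained the first finite-time type II solutions, with a continuum of rates. Kim \cite{Kim} then constructed smooth radial ones, with the rates $(T-t)^{2L}$, $L\in\mathbb N$.

Equation \eqref{stat} has many other solutions \cite{Ding}, called \emph{excited states}, and much less is known about their role in the dynamics. Chung and Han \cite{CH} recently found a global solution of \eqref{NLS} which oscillates between two sign-changing states, without concentration. For the quintic wave equation, Chen, Holmer and Shen \cite{CHS} constructed a finite-time singularity with two sign-changing bubbles. To our knowledge, it has remained open whether an excited state can be the bubble of a finite-time singularity of \eqref{NLS}. We show that it can.

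Write $x_1+ix_2=re^{i\theta}$. We call $f$ \emph{$m$-equivariant} if $e^{-im\theta}f$ is independent of $\theta$ and even in $x_3$. This property is preserved by \eqref{NLS}. For $m\ge1$, the \emph{vortex} of winding number $m$ is the solution of \eqref{stat} given by
\begin{equation}\label{vortex}
Q_m(x)\coloneqq r^{-\frac12}e^{im\theta}v_m(r,x_3),\qquad -\Delta_{\Hy^2}v_m+\big(m^2-\tfrac14\big)v_m=v_m^5.
\end{equation}
Here $\Hy^2=\{(r,x_3):r>0\}$ is the hyperbolic half-plane, and $v_m\in H^1(\Hy^2)$ is the positive solution which is radial about $(1,0)$; see Section~\ref{sec:lin}. The vortex vanishes on the $x_3$-axis and has $E(Q_m)>E(W)$. For related solutions with magnetic potentials, see \cite{AT,CS}. Our main result is the following.

\begin{thm}[Smooth vortex blow-up]\label{thm:main}
Let $k\ge1$ be an integer and let $\delta^*>0$. There exist $T\in(0,\infty)$ and a $1$-equivariant solution $u\in C^\infty([0,T);\cS(\R^3))$ of \eqref{NLS} with the following properties, where $\la(t)=(T-t)^{2k}$.
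\begin{enumerate}
\item (Closeness to the vortex) We have $\sup_{0\le t<T}\|u(t)-(Q_1)_{\la(t)}\|_{\dot H^1}<\delta^*$.
\item (Type II blow-up) The solution blows up at $T$, and there is a compactly supported $u^*\in H^4$ such that
\[
u(t)-(Q_1)_{\la(t)}\to u^*\quad\text{in }H^1\quad\text{as }t\to T.
\]
\item (Asymptotic profile) For some $a\in\mathbb C\setminus\{0\}$,
\[
u^*(x)=a(x_1+ix_2)|x|^{2k-2}+O(|x|^{2k+1})\quad\text{as }x\to0.
\]
\end{enumerate}
\end{thm}

No other vortex can behave in this way.

\begin{thm}[Higher winding numbers]\label{thm:no}
Let $m\ge2$ and $T<\infty$. There is no $m$-equivariant solution $u\in C([0,T);H^1)$ of \eqref{NLS} such that, as $t\to T$,
\[
u(t)-(Q_m)_{\la(t),\gamma(t)}\to u^*\quad\text{in }\dot H^1,\qquad \la(t)\to0,
\]
for some functions $\la>0$, $\gamma\in\R$ and some $u^*\in H^4$.
\end{thm}

\subsection{Discussion of the results}

\begin{rem}[Method and novelty]
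We build a profile by inverting the linearized operator on functions with prescribed growth, as in \cite{MRR,Kim}, and we alternate this with a linear problem away from the bubble, as in \cite{KST,OP,Schmid,dPMW}. The exact solution is obtained by compactness from the singular time, following \cite{Merle,CMM}.

In \cite{Kim}, the remainder is controlled by a Kato smoothing estimate, which rests on the absence of embedded eigenvalues at $W$. We do not know whether this spectral property holds at $Q_1$. We therefore make the error of the profile smaller than every power of $T-t$, so that an energy estimate with a polynomial loss is sufficient. Even this estimate is not standard, because the zero modes at $Q_1$ decay like $|x|^{-2}$ and do not belong to $\dot H^{-1}$. We prove it by a normal form built from pairings with the zero modes at all dyadic radii. Such pairings at every radius are also used in \cite{CH}, for a non-concentrating state.
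\end{rem}

\begin{rem}[Comparison with wave equations]
At infinity $Q_m$ decays like the ground state in dimension $2m+3$. Thus Theorem~\ref{thm:main} is analogous to the five-dimensional wave solutions of Jendrej \cite{J5}, in which a regular background drives the collapse. The coupling of a dipole tail to the gradient of the background also appears in \cite{CHS}. The proof of Theorem~\ref{thm:no} adapts the energy comparison introduced in \cite{Jspeed} to bound the speed of type II blow-up for waves.
\end{rem}

\begin{rem}[Scope]
Together, the two theorems show that $Q_m$, $m\ge1$, is the bubble of an $m$-equivariant one-bubble singularity with asymptotic profile in $H^4$ if and only if $m=1$. Negative $m$ are covered by a reflection. Theorem~\ref{thm:no} says nothing about rougher profiles or about solutions without symmetry, and we do not study the stability of the solutions in Theorem~\ref{thm:main}.
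\end{rem}

\subsection{Strategy of the proof}
Suppose that $u\approx(Q_m)_\la+z$ with $z$ regular. The bubble has mass proportional to $\la^2$. It exchanges mass with $z$ through their interaction, which has size $\la^{m+\frac12}|\nabla^mz(t,0)|$. This gives the formal law
\[
|\la\la'|\sim\la^{m+\frac12}|\nabla^mz(t,0)|.
\]
The scale can vanish in finite time only if $m<3/2$. For $m=1$, a background whose gradient at the origin is of order $(T-t)^{k-1}$ gives $\la\sim(T-t)^{2k}$.

Section~\ref{sec:lin} collects the properties of the linearized operator $H$. In Section~\ref{sec:profile} we start from a polynomial solution of the free equation with the required gradient and improve the error step by step. Each step solves a free Schr\"odinger equation, then an elliptic equation for $H$, and finally a linear system of Euler type for the scale and the phase. It gains a fixed power of $\ep=\la/\sqrt{T-t}$.

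In Section~\ref{sec:energy} we estimate the flow linearized at the resulting profile. Pairing with the zero modes up to the parabolic scale costs a factor $\ep^{-1/2}$. A direct energy estimate inherits this factor and allows stretched exponential growth. We split the offending term into dyadic annuli and integrate each piece by parts in time against the zero-mode coefficient measured at the same radius. The resulting terms are summable, and the loss becomes polynomial. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and Theorem~\ref{thm:no} is proved in Section~\ref{sec:no}.

\section{Notation and preliminaries}

We use the real inner product $(f,g)\coloneqq\operatorname{Re}\int f\bar g\,dx$ and write $\jp x\coloneqq(1+|x|^2)^{1/2}$ and $\Lambda\coloneqq\frac12+x\cdot\nabla$. A subscript $m$ on a function space denotes its $m$-equivariant part. A smooth $m$-equivariant function vanishes to order $m$ at the origin, and a $1$-equivariant function is odd. We fix a smooth radial cutoff $\chi$, equal to one for $|x|\le1$ and to zero for $|x|\ge2$.

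We set $N(u)\coloneqq|u|^4u$ and denote its real derivatives by $N'$ and $N''$. The equation and its linearization are expressed through
\[
\Phi(u)\coloneqq i\partial_tu+\Delta u+N(u),\qquad H_U\coloneqq-\Delta-N'(U).
\]
The operator $H_U$ is real-linear and symmetric. For $Q=Q_m$ we write $H\coloneqq H_Q$, $q\coloneqq|Q|$, and
\[
\xi_1\coloneqq-\Lambda Q,\qquad \xi_2\coloneqq iQ,\qquad \beta\cdot\xi\coloneqq\beta_1\xi_1+\beta_2\xi_2\quad(\beta\in\R^2).
\]

The transformation $u(t,x)\mapsto\overline{u(T-t,x_1,-x_2,x_3)}$ preserves \eqref{NLS}, the $m$-equivariance and $Q_m$. We use it throughout, so that \emph{the singularity is approached as $t\downarrow0$}.

\section{Linearized operator and coercivity}\label{sec:lin}

\subsection{Spectral properties}
We rely on two results for the equation $-\Delta_{\Hy^2}v+\mu v=v^5$ with $\mu>0$.
\begin{itemize}
\item (Mancini and Sandeep \cite{MS}) It has a positive solution $v\in H^1(\Hy^2)$, unique up to isometries. This solution is radial about a point and minimizes the quotient $\int(|\nabla v|^2+\mu v^2)/\|v\|_{L^6}^2$.
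\item (Ganguly and Sandeep \cite[Theorem 1.1]{GS}) The kernel of $-\Delta_{\Hy^2}+\mu-5v^4$ in $H^1(\Hy^2)$ is two-dimensional, and consists of the derivatives of $v$ along Killing fields.
\end{itemize}
We apply them with $\mu=m^2-\frac14$. For $f=r^{-1/2}e^{im\theta}v(r,x_3)$, we have
\[
\int_{\R^3}|\nabla f|^2=2\pi\int_{\Hy^2}(|\nabla v|^2+\mu|v|^2),\qquad \int_{\R^3}|f|^6=2\pi\int_{\Hy^2}|v|^6.
\]
Hence \eqref{vortex} defines a weak solution of \eqref{stat}, which is smooth by elliptic regularity.

\begin{lem}[Spectral properties of $H$]\label{lem:spec}
Let $m\ge1$ and $Q=Q_m$.
\begin{enumerate}
\item (Decay) We have $|\nabla^jQ|\lesssim\jp x^{-m-1-j}$ for all $j\ge0$.
\item (Kernel) On $\dot H^1_m$, the form $(Hf,f)$ has Morse index one, and its kernel is spanned by $\xi_1,\xi_2$. The matrix $(i\xi_j,\xi_l)$ is invertible, with $(i\xi_1,\xi_2)=\|Q\|_{L^2}^2$.
\item (Eigenmodes) There are $e_0>0$ and $Y_\pm\in\cS_m$ such that
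\[
HY_\pm=\pm ie_0Y_\pm,\qquad (iY_-,Y_+)\ne0,\qquad (iY_\pm,\xi_j)=0.
\]
\item (Coercivity) Let $Z_1,Z_2\in L^{6/5}$ be such that the matrix $(Z_j,\xi_l)$ is invertible. For some $C>0$ and all $f\in\dot H^1_m$,
\begin{equation}\label{coer}
C^{-1}\|f\|_{\dot H^1}^2\le(Hf,f)+C\sum_\pm(iY_\pm,f)^2+C\sum_j(Z_j,f)^2.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Inversion in the unit circle is an isometry of $\Hy^2$ which fixes $(1,0)$. Therefore $Q(x)=|x|^{-1}Q(x/|x|^2)$. Since $Q$ is smooth and vanishes to order $m$ at the origin, (1) follows.

For $f=e^{im\theta}(f_1+if_2)$ with $f_1,f_2$ real, we have $Hf=e^{im\theta}(L_+f_1+iL_-f_2)$, where
\[
L_+=-\Delta+m^2r^{-2}-5q^4,\qquad L_-=-\Delta+m^2r^{-2}-q^4.
\]
As $q>0$ off the axis and $L_-q=0$, the operator $L_-$ is nonnegative with kernel $\R q$. The minimizing property and $(L_+q,q)<0$ show that $L_+$ has index one. By \cite{GS}, its kernel is spanned by $\Lambda q$ and $\partial_3q$, and the latter is odd in $x_3$. Finally $(\Lambda Q,Q)=-\|Q\|_{L^2}^2$. This proves (2).

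For (3) we follow \cite{DM}. The function $f=q+\Lambda q$ is orthogonal to $q$ and satisfies $(L_+f,f)<0$. The inequality persists for $\mathbf 1_{[1/n,n]}(L_-)f$ with $n$ large, and this function is in the range of $L_-^{1/2}$. Thus $L_-^{1/2}L_+L_-^{1/2}$ has negative spectrum. It is a relatively compact perturbation of $L_-^2$, so it has an eigenvalue $-e_0^2<0$, with an eigenfunction $g$. Put
\[
Y_1=L_-^{1/2}g,\qquad Y_2=-e_0^{-1}L_+Y_1,\qquad Y_\pm=e^{im\theta}(Y_1\pm iY_2).
\]
Then $L_-Y_2=e_0Y_1\ne0$ and $(-\Delta\mp ie_0)Y_\pm=N'(Q)Y_\pm$. The kernel of $(-\Delta\mp ie_0)^{-1}$ decays exponentially, so iteration gives $Y_\pm\in\cS$. We also have
\[
(HY_\pm,Y_\pm)=0,\qquad (HY_-,Y_+)=-2(L_-Y_2,Y_2)<0,\qquad (HY_\pm,\xi_j)=0,
\]
which yields (3).

In particular, the form has signature $(1,1)$ on the span of $Y_\pm$. By (2), it is nonnegative on the complement $\{(iY_\pm,f)=0\}$, where it vanishes only on the kernel. Since $N'(Q):\dot H^1\to\dot H^{-1}$ is compact, (4) follows.
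\end{proof}

\subsection{Inversion of $H$}
From now until the end of Section~\ref{sec:proof}, we take $m=1$ and fix $k\ge1$. Let $S^\nu$ be the space of smooth $1$-equivariant functions with $|\nabla^jf|\lesssim_j\jp y^{\nu-j}$ for all $j$. Thus $Q,\xi_j\in S^{-2}$.

\begin{lem}\label{lem:inv}
There is a continuous linear map $S^{-2}\ni f\mapsto(V,\beta)\in S^0\times\R^2$ such that $f=HV+i\beta\cdot\xi$. If $f$ is orthogonal to $\xi_1$ and $\xi_2$, then $\beta=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:spec}(2), we can subtract $i\beta\cdot\xi$ and assume that $(f,\xi_j)=0$. Since $f$ is odd, the function
\[
V_0(y)=\frac1{8\pi}\int\Big(\frac1{|y-y'|}-\frac1{|y+y'|}\Big)f(y')\,dy'
\]
solves $-\Delta V_0=f$. The kernel is $O(|y||y'|^{-2})$ for $|y'|\ge2|y|$, so $V_0$ is bounded. Rescaled interior estimates give $V_0\in S^0$. The remainder $f-HV_0=N'(Q)V_0$ lies in $S^{-8}$ and, after an integration by parts, is orthogonal to $\xi_j$. By the Fredholm alternative, it equals $HV_1$ for a unique $V_1\in\dot H^1_1$ which is $\dot H^1$-orthogonal to the kernel. Elliptic regularity shows that $V_1$ is bounded, and then that $V_1\in S^0$. We take $V=V_0+V_1$.
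\end{proof}

Let $h(y)\coloneqq y_1+iy_2$ and $c_*\coloneqq2k\|Q\|_{L^2}^2/\int rq^5$. We have $H(-ic_*h)=ic_*q^4h$, and $c_*$ is chosen so that $2ki\xi_1-ic_*q^4h$ is orthogonal to $\xi_1,\xi_2$. Lemma~\ref{lem:inv} therefore gives a profile
\begin{equation}\label{P}
P=-ic_*h+P_0,\qquad P_0\in S^0,\qquad HP=2ki\xi_1.
\end{equation}
It also gives $\zeta_1,\zeta_2\in S^0$ and a real $2\times2$ matrix $M$ such that
\begin{equation}\label{zeta}
-2ki\Lambda\xi_j+N''(Q)(P,\xi_j)=H\zeta_j-i\sum_lM_{lj}\xi_l.
\end{equation}
The value of $M$ will play no role.

\section{Modified profiles}\label{sec:profile}

\subsection{Function classes}
For $0<t\le\frac14$, we set
\begin{gather*}
\la\coloneqq t^{2k},\qquad \kappa\coloneqq4k-1,\qquad \ep\coloneqq\la/\sqrt t=t^{\kappa/2},\qquad y\coloneqq x/\la,\\
\rho\coloneqq(t+|x|^2)^{1/2},\qquad d\coloneqq\la\jp y,\qquad \chi_*\coloneqq\chi(x/\sqrt t)=\chi(\ep y).
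\end{gather*}
For a function $\varphi(t,y)$, we write $[\varphi]\coloneqq\la^{-1/2}\varphi(t,x/\la)$. Then
\begin{equation}\label{dt}
\la^2\partial_t[\varphi]=\ep^2[(t\partial_t-2k\Lambda)\varphi].
\end{equation}
The \emph{inner region} is $|x|\le2\sqrt t$, that is, $|y|\le2/\ep$. We write $\varphi=\cO(\ep^p\jp y^\nu)$ if, in this region,
\[
|(t\partial_t)^j\nabla_y^l\varphi|\lesssim_{j,l}\ep^p\jp y^{\nu-l}\qquad(j,l\ge0).
\]
The notation $\cO(\ep^p)$ is also used for functions of $t$ alone.

For $p\in\R$, put $a_p\coloneqq2k-1+(p-\frac74)\kappa$. Let $\cA_p$ and $\cE_p$ be the spaces of smooth $1$-equivariant functions on $(0,\frac14]\times\R^3$ which vanish for $|x|\ge2$ and satisfy, for all $j,l\ge0$,
\begin{align*}
|\partial_t^j\nabla^lz|&\lesssim\rho^{a_p-2j}(d/\rho)^{3/4}d^{-l}&&(z\in\cA_p),\\
|\partial_t^j\nabla^lf|&\lesssim\rho^{a_p-2j}(d/\rho)^{3/4}d^{-2-l}&&(f\in\cE_p).
\end{align*}
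Corrections will lie in $\cA_p$, and errors in $\cE_p$. In the inner region, these conditions are equivalent to
\begin{equation}\label{inner}
z=[\cO(\ep^p\jp y^{3/4})],\qquad f=\la^{-2}[\cO(\ep^p\jp y^{-5/4})].
\end{equation}
Outside of it, $d\sim\rho\sim|x|$, and the functions extend smoothly to $t=0$ for $x\ne0$. The intersections $\cA_\infty=\cE_\infty$ over all $p$ consist of functions which are smooth up to $t=0$ and vanish to infinite order at $(0,0)$.

\begin{lem}[Free equation]\label{lem:free}
Assume that $a\coloneqq a_p$ is positive and not an integer. For $f\in\cE_p$, there is $z\in\cA_p$ such that $(i\partial_t+\Delta)z-f\in\cE_\infty$.
\end{lem}

\begin{proof}
Take a partition of unity $1=\sum_{\ell\in2^{\mathbb Z}}\psi(\rho/\ell)$ with $\psi\in C_c^\infty((\frac12,2))$. The pieces of $f$ with $\ell>\frac18$ add up to an element of $\cE_\infty$. For $\ell\le\frac18$, let
\[
F(t,x)\coloneqq\ell^{2-a}\big(\psi(\rho/\ell)f\big)(\ell^2t,\ell x),\qquad \delta\coloneqq\ell^\kappa.
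\]
All bounds below are uniform in $\ell$. The function $F$ is supported in $\frac14\le t+|x|^2\le4$ and satisfies $|\partial_t^j\nabla^lF|\lesssim(|x|+\delta)^{-5/4-l}$. A dyadic decomposition in $x$ gives, for its spatial Fourier transform and every $n$,
\[
|\partial_t^j\partial_\omega^\beta\widehat F|\lesssim\jp\omega^{-\frac74-|\beta|}\jp{\delta\omega}^{-n}.
\]
We solve $(i\partial_t+\Delta)Z=F$ for $t\ge0$ by
\begin{equation}\label{Z}
\widehat Z(t,\omega)\coloneqq i\int_0^\infty e^{is|\omega|^2}\widehat F(t+s,\omega)\,ds.
\end{equation}
If $G$ is smooth with bounded support, then $l+1$ integrations by parts give $\int_0^\infty s^le^{is|\omega|^2}G(s)ds=O(\jp\omega^{-2l-2})$. Hence $|\partial_t^j\partial_\omega^\beta\widehat Z|\lesssim\jp\omega^{-15/4-|\beta|}\jp{\delta\omega}^{-n}$, and
\begin{equation}\label{Zest}
|\partial_t^j\nabla^lZ|\lesssim(|x|+\delta)^{\frac34-l}\jp x^{-n}.
\end{equation}
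For $l=0$ we have used that $Z$ is odd. Moreover, $Z=0$ for $t\ge4$.

The function $Z$ is also bounded in $C^\infty([0,\frac18];\cS)$. Indeed, $(1-\chi(8x))F$ is uniformly smooth. The remaining part of $F$ vanishes for $t\le\frac3{16}$, so for $t\le\frac18$ we can integrate by parts in \eqref{Z} without boundary terms. Let $\Pi$ be the sum of the terms of degree less than $a$ in the Taylor series of $Z$ at $(0,0)$, where $t$ has degree two. Since $F$ vanishes near $(0,0)$, we have $(i\partial_t+\Delta)\Pi=0$. Define
\[
z\coloneqq\chi(x)\sum_{\ell\le1/8}\ell^a(Z-\Pi)(t/\ell^2,x/\ell).
\]

We estimate $\partial_t^j\nabla^l$ of the sum at a given point. By Taylor's formula, the terms with $\ell\ge4\rho$ contribute $\sum\ell^{a-\lceil a\rceil}\rho^{\lceil a\rceil-2j-l}\lesssim\rho^{a-2j-l}$. The terms $\Pi$ with $\ell<4\rho$ contribute $\sum\ell^{a-\lfloor a\rfloor}\rho^{\lfloor a\rfloor-2j-l}\lesssim\rho^{a-2j-l}$. When $l=0$ and $|x|\le\sqrt t$, oddness improves both bounds by a factor $|x|/\rho$. It remains to treat the terms $Z$ with $\sqrt t/2\le\ell<4\rho$. If $|x|\le\sqrt t$, there are boundedly many of them, and $\ell\sim\rho$, $\ell\delta\sim\la$. If $|x|\ge\sqrt t$, they are summable thanks to the last factor in \eqref{Zest}. In both cases \eqref{Zest} gives the required bound. Thus $z\in\cA_p$, and the commutator with $\chi$ belongs to $\cE_\infty$.
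\end{proof}

\subsection{Admissible profiles}
The recursion $(2j+2)(2j+5)c_{j+1}=-i(k-1-j)c_j$, with $c_0=-ic_*$, defines a polynomial solution of the free equation,
\[
z_0\coloneqq(x_1+ix_2)\sum_{j=0}^{k-1}c_jt^{k-1-j}|x|^{2j},\qquad c_{k-1}\ne0.
\]
It satisfies $z_0=[-ic_*\ep^2h+\cO(\ep^4\jp y^3)]$. For $\sigma\in\R^2$, write $\varphi^\sigma\coloneqq\varphi_{e^{\sigma_1},\sigma_2}$, so that $\partial_{\sigma_j}Q^\sigma=\xi_j^\sigma$. We consider profiles of the form
\begin{equation}\label{U}
U=U(\sigma,g)\coloneqq\chi_*[Q^{\sigma(t)}+\ep^2P_0]+\chi(x)z_0+g.
\end{equation}
We call $(\sigma,g)$ \emph{admissible} if $\sigma=\cO(\ep^{1/2})$ and $g\in\cA_{5/2}$. In the inner region we then have $U=[Q^\sigma+G]$, where
\begin{equation}\label{G}
Q^\sigma-Q=\cO(\ep^{1/2}\jp y^{-2}),\qquad G=\cO(\ep^2\jp y),\qquad G-\ep^2P=\cO(\ep^{5/2}\jp y^2).
\end{equation}
For $|x|\ge\sqrt t$, we have $|\partial_t^j\nabla^lU|\lesssim\rho^{2k-1-2j-l}$. We associate with $U$ the linearized operator and the corrected zero modes
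\[
\cL\coloneqq i\partial_t-H_U,\qquad \Xi_j\coloneqq\chi_*[\xi_j^\sigma+\ep^2\zeta_j].
\]

\begin{lem}[Linearization]\label{lem:linz}
Let $(\sigma,g)$ be admissible and $p\in\R$. Let $z\in\cA_p$, $V(t,y)=\cO(\ep^p)$ and $\tau(t)=\cO(\ep^{p-2})$. Modulo $\cE_{p+1/2}$, we have
\begin{align}
\cL z&\equiv(i\partial_t+\Delta)z+\chi_*N'([Q])z,\label{La}\\
\cL(\chi_*[V])&\equiv-\la^{-2}\chi_*[HV],\label{Lb}\\
\cL(\tau\cdot\Xi)&\equiv it^{-1}\chi_*[(t\tau'-M\tau)\cdot\xi].\label{Lc}
\end{align}
The bounds are uniform on bounded sets of admissible pairs. Moreover,
\begin{equation}\label{HXi}
\Xi_j=[\cO(\jp y^{-2})],\qquad H_U\Xi_j=t^{-1}[K_j],\qquad K_j=\cO(\jp y^{-2}).
\end{equation}
\end{lem}

\begin{proof}
In the inner region, $\cO(\ep^{p+2})$ and $\cO(\ep^{p+1/2}\jp y^{-2})$ are both $\cO(\ep^{p+1/2}\jp y^{-5/4})$. By \eqref{inner}, such terms are negligible. This covers all terms in which $\chi_*$ is differentiated and, by \eqref{dt}, the time derivative in \eqref{Lb}.

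By \eqref{G}, $Q^\sigma+sG-Q=\cO(\ep^{1/2}\jp y^{-1/2})$ for $0\le s\le1$. Since also $Q=\cO(\jp y^{-1/2})$, we get
\begin{equation}\label{pot}
\begin{aligned}
N'(Q^\sigma+G)-N'(Q)&=\cO(\ep^{1/2}\jp y^{-2}),\\
N''(Q^\sigma+sG)-N''(Q)&=\cO(\ep^{1/2}\jp y^{-3/2}).
\end{aligned}
\end{equation}
The first bound proves \eqref{Lb}, and \eqref{La} in the inner region. Outside of it, $N'(U)=O(\rho^{2\kappa-2})$, so $N'(U)z$ obeys the bounds of $\cE_{p+2}$.

Next, $(\Delta+N'(Q^\sigma))\xi_j^\sigma=0$. By \eqref{G} and the second bound in \eqref{pot},
\begin{align*}
(\Delta+N'(Q^\sigma+G))\xi_j^\sigma&=\int_0^1N''(Q^\sigma+sG)(G,\xi_j^\sigma)\,ds\\
&=\ep^2N''(Q)(P,\xi_j)+\cO(\ep^{5/2}\jp y^{-2}).
\end{align*}
This gives \eqref{HXi}. Together with \eqref{dt} and \eqref{zeta}, it also gives
\[
\cL(\chi_*[\tau\cdot\xi^\sigma])\equiv t^{-1}\chi_*\big[i(t\tau'-M\tau)\cdot\xi+H(\tau\cdot\zeta)\big].
\]
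Adding \eqref{Lb} with $V=\ep^2\tau\cdot\zeta$, we obtain \eqref{Lc}.
\end{proof}

Integrating these formulas along a segment, we see that two admissible pairs satisfy
\begin{equation}\label{Lip}
\sigma-\tilde\sigma=\cO(\ep^{p-2}),\ \ g-\tilde g\in\cA_p\quad\Longrightarrow\quad\Phi(U(\sigma,g))-\Phi(U(\tilde\sigma,\tilde g))\in\cE_p.
\end{equation}

\begin{prop}[Modified profile]\label{prop:profile}
For every $\delta>0$, there is an admissible pair such that $U=U(\sigma,g)$ has the following properties.
\begin{enumerate}
\item We have $\|\Phi(U)(t)\|_{H^s}\lesssim_{s,n}t^n$ for all $s,n\ge0$.
\item For small $t$, we have $|N'(U)-N'([Q])|\le\delta|x|^{-2}$.
\item As $t\to0$, $U-[Q]\to u^*$ in $H^1$. The limit is compactly supported and belongs to $H^4$. It satisfies $\|u^*\|_{H^1}\le\delta$ and
\[
u^*=c_{k-1}(x_1+ix_2)|x|^{2k-2}+O(|x|^{2k+1}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
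\textbf{Step 1.} We show that $\Phi(U(0,0))\in\cE_{11/4}$. In the inner region,
\[
[G]=z_0+[\ep^2P_0]-(1-\chi_*)[Q+\ep^2P_0],\qquad G=\ep^2P+\cO(\ep^4\jp y^3).
\]
Using \eqref{dt} and $(i\partial_t+\Delta)z_0=0$, we find
\[
(i\partial_t+\Delta)[G]=\la^{-2}[\ep^2\Delta P+\cO(\ep^4)],\qquad N(Q+G)-N(Q)=\ep^2N'(Q)P+\cO(\ep^4).
\]
Therefore, by \eqref{P},
\[
\Phi(U)=\la^{-2}[\ep^2(2ki\xi_1-HP)+\cO(\ep^4)]=\la^{-2}[\cO(\ep^{11/4}\jp y^{-5/4})].
\]
Outside the inner region, $\Phi(U)=N(\chi z_0)+[\Delta,\chi]z_0$, which obeys the bounds of $\cE_{15/4}$.

\textbf{Step 2.} Choose $p_0\in(\frac52,\frac{11}4)$ such that, for each $p\in p_0+\frac12\mathbb N_0$, the number $a_p$ is not an integer and $(p-2)\kappa/2$ is not the real part of an eigenvalue of $M$. Only countably many values are excluded. Suppose that $(\sigma,g)$ is admissible and that $f\coloneqq\Phi(U(\sigma,g))\in\cE_p$ for such a $p$. We improve the error to $\cE_{p+1/2}$.

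Lemma~\ref{lem:free} gives $z\in\cA_p$ with $(i\partial_t+\Delta)z+f\in\cE_\infty$. Write $\chi_*N'([Q])z=\la^{-2}[\varphi]$. Then $\varphi=\cO(\ep^p\jp y^{-2})$ is supported in the inner region, and $(1-\chi_*)\varphi=\cO(\ep^{p+2})$. Applying Lemma~\ref{lem:inv} for each $t$, we obtain
\[
\varphi=HV+i\beta\cdot\xi,\qquad V=\cO(\ep^p),\qquad\beta=\cO(\ep^p).
\]
The system
\[
t\tau'-M\tau=-\ep^{-2}\beta
\]
has a solution $\tau=\cO(\ep^{p-2})$. To find it, we integrate from $t=0$ on the spectral subspace of $M$ where the real parts are less than $(p-2)\kappa/2$, and from $t=\frac14$ on the complementary one. For $0\le s\le1$, the pairs
\[
\sigma_s\coloneqq\sigma+s\tau,\qquad g_s\coloneqq g+s\big(z+\chi_*[V+\ep^2\tau\cdot\zeta]\big)
\]
are admissible, and $\partial_sU(\sigma_s,g_s)=z+\chi_*[V]+\tau\cdot\Xi$, with $\Xi$ evaluated at $\sigma_s$. Lemma~\ref{lem:linz} gives $\partial_s\Phi(U(\sigma_s,g_s))\equiv-f$ modulo $\cE_{p+1/2}$, uniformly in $s$. Hence $\Phi(U(\sigma_1,g_1))\in\cE_{p+1/2}$.

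\textbf{Step 3.} We iterate Step 2 and sum the corrections by Borel's method. That is, we cut off the $j$th corrections of $\sigma$ and $g$ to the regions $t\lesssim\rho_j$ and $\rho\lesssim\rho_j$, where $\rho_j\to0$ sufficiently fast. The sum differs from the pair obtained at level $p$ by $\cO(\ep^{p-2})$ and by an element of $\cA_p$. By \eqref{Lip}, its error belongs to $\cE_\infty$.

Next we multiply $\chi z_0+g$ by $\chi(x/R)$, with $R$ small. This changes $g$ by an element of $\cA_\infty$, so the error stays in $\cE_\infty$. Finally, we look for $V\in\cA_\infty$ with $V(0,\cdot)=0$ such that
\[
\Phi(U+V)=\Phi(U)+(i\partial_t+\Delta)V+N(U+V)-N(U)
\]
vanishes to infinite order at $t=0$ for $x\ne0$. This condition determines the functions $\partial_t^jV(0,\cdot)$ recursively. They vanish to infinite order at $x=0$, because $\Phi(U)$ does and the derivatives of $U(t,x)$ at $t=0$ grow at most like powers of $1/|x|$. Borel's lemma provides $V$. Adding it to $g$ gives (1).

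Property (2) follows from \eqref{pot} in the inner region. Outside of it, $|x|^2(|U|^4+|[Q]|^4)\lesssim R^6+o(1)$ as $t\to0$. For (3), note that $\chi_*[Q^\sigma+\ep^2P_0]-[Q]\to0$ in $H^1$. By dominated convergence, $\chi z_0+g$ converges in $H^1$ to its value $u^*$ at $t=0$, which is small when $R$ is. The remaining assertions follow from $|\nabla^lg(0,x)|\lesssim|x|^{a_{5/2}-l}$ and $a_{5/2}=5k-\frac74\ge\max\{2k+1,\frac{13}4\}$.
\end{proof}

\section{Energy estimate for the linearized flow}\label{sec:energy}

We fix the profile $U$ of Proposition~\ref{prop:profile}, with $\delta$ small, and consider $1$-equivariant solutions of $\cL w=F$ for small $t$.

For $R\in\{R_0,2R_0,4R_0,\dots\}$, let
\[
\Xi_j^R\coloneqq\chi(y/R)\Xi_j,\qquad\Gamma^R_{lj}\coloneqq\la^{-2}(i\Xi_l^R,\Xi_j).
\]
We have $\Gamma^R_{lj}=(i\xi_l,\xi_j)+O(R^{-1}+\ep^{1/2})$ and $|t\partial_t\Gamma^R|\lesssim1$. We fix $R_0$ so large that these matrices are uniformly invertible for small $t$. There is then a unique decomposition
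\begin{equation}\label{dec}
w=c\cdot\Xi+\eta,\qquad c\in\R^2,\qquad(i\Xi_l^{R_0},\eta)=0\quad(l=1,2).
\end{equation}
The eigenmodes are measured by
\[
\alpha_\pm\coloneqq\la^{-2}(i[Y_\mp],\eta).
\]
Note that $|c|+\|\eta\|_{\dot H^1}+|\alpha_\pm|\lesssim\|w\|_{\dot H^1}$.

\begin{prop}[Polynomial loss]\label{prop:lin}
For every integer $s\ge2$, there are $\ell_s,n_s>0$ with the following property. Let $n\ge n_s$ and $0<t_*<t_1$, where $t_1$ is sufficiently small depending on $s$ and $n$. If $w,F\in C([t_*,t_1];H^s_1)$ satisfy $\cL w=F$ and $w(t_*)\in\R[Y_+]$, then
\begin{equation}\label{linest}
\sup_{[t_*,t_1]}t^{\ell_s-n}\|w\|_{H^s}\lesssim_{s,n}\sup_{[t_*,t_1]}t^{-n}\|F\|_{H^s}+t_1^{-n}|\alpha_+(t_1)|.
\end{equation}
The constant is independent of $t_*$ and $t_1$.
\end{prop}

\begin{proof}
In Steps 1--3, the implicit constants do not depend on $n$. We set
\[
X\coloneqq\|\eta\|_{\dot H^1}+\ep^{1/2}|c|,\qquad\cZ\coloneqq\la^{-2}(X+t\|F\|_{\dot H^1}),\qquad b\coloneqq c'-t^{-1}Mc.
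\]
Thus $\ep^2\cZ=X/t+\|F\|_{\dot H^1}$. We apply \eqref{Lc} with $p=2$ and constant $\tau$. The error is supported in the inner region, and by \eqref{inner} it is $O(\ep^{1/2}/t)$ in $\dot H^1$. Since also $\|\chi_*[\xi_j]-\Xi_j\|_{\dot H^1}\lesssim\ep^{1/2}$, we obtain
\begin{equation}\label{eta}
\partial_t\eta=-iH_U\eta-b\cdot\Xi+\tilde F,\qquad\|\tilde F\|_{\dot H^1}\lesssim\ep^2\cZ.
\end{equation}

\textbf{Step 1.} We derive modulation estimates at each radius $R\le4/\ep$. Let $\phi=[\cO(\jp y^{-2})]$ be supported in $|y|\le2\min\{R,1/\ep\}$. Then $\|\phi\|_{L^{6/5}}+\|t\partial_t\phi\|_{L^{6/5}}\lesssim\la^2R^{1/2}$. By Sobolev's inequality, \eqref{eta} and $\ep^2R^{1/2}\lesssim R^{-3/2}$, we have $|\la^{-2}(i\phi,\eta)|\lesssim R^{1/2}\|\eta\|_{\dot H^1}$ and
\begin{equation}\label{test}
\frac d{dt}\big\{\la^{-2}(i\phi,\eta)\big\}=-\la^{-2}(H_U\phi,\eta)-\la^{-2}(i\phi,b\cdot\Xi)+O(R^{-3/2}\cZ).
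\end{equation}
Define $D_R\in\R^2$ by $(\Gamma^RD_R)_l=\la^{-2}(i\Xi_l^R,\eta)$. By \eqref{HXi}, $\|H_U\Xi_l^R\|_{L^{6/5}}\lesssim R^{-3/2}$. Taking $\phi=\Xi_l^R$, we get
\begin{equation}\label{DR}
|D_R|\lesssim R^{1/2}\|\eta\|_{\dot H^1},\qquad|b+D_R'|\lesssim R^{-3/2}\cZ.
\end{equation}
Since $D_{R_0}=0$, it follows that $|b|\lesssim\cZ$. For $R>2/\ep$, the vector $D_R$ does not depend on $R$. We denote it by $D_\infty$ and put $\tilde c\coloneqq c+D_\infty$. Using \eqref{DR} with $2/\ep<R\le4/\ep$, we find
\begin{equation}\label{ctilde}
\ep^{1/2}|\tilde c-c|\lesssim\|\eta\|_{\dot H^1},\qquad\ep^{1/2}|\tilde c'|\lesssim\ep^2\cZ.
\end{equation}

Next, let $\psi_{R_0}\coloneqq\chi(y/R_0)$, and $\psi_R\coloneqq\chi(y/R)-\chi(2y/R)$ for $R>R_0$. With $K=(K_1,K_2)$ from \eqref{HXi}, define
\[
B_R\coloneqq\la^{-2}([\psi_RK],\eta)\in\R^2,\qquad\text{so that}\qquad(H_U\Xi,\eta)=\ep^2\sum_RB_R.
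\]
Here $B_R=0$ for $R>4/\ep$. For $\phi=-i[\psi_RK_j]$, we have $\|H_U\phi\|_{L^{6/5}}\lesssim R^{-3/2}$ and $\la^{-2}|(i\phi,\Xi_l)|\lesssim R^{-1}$. Hence \eqref{test} and $|b|\lesssim\cZ$ give
\begin{equation}\label{BR}
|B_R|\lesssim R^{1/2}X,\qquad|B_R'|\lesssim R^{-1}\cZ.
\end{equation}

The same computation applies to $\phi=[Y_\mp]$. By Lemma~\ref{lem:spec}(3) and \eqref{pot}, we have $\|H_U\phi\pm ie_0\la^{-2}\phi\|_{L^{6/5}}\lesssim\ep^{1/2}$ and $\la^{-2}|(i\phi,\Xi_l)|\lesssim\ep^{1/2}$. The terms coming from $\partial_t\phi$ and $\tilde F$ are $O(\ep^2\cZ)$. Therefore
\begin{equation}\label{alpha}
|\alpha_\pm'\mp e_0\la^{-2}\alpha_\pm|\lesssim\ep^{1/2}\cZ.
\end{equation}

\textbf{Step 2.} We correct the energy. We have $|\partial_tN'(U)|\lesssim t^{-1}|x|^{-2}$ and $|N'(U)|\lesssim|x|^{-2}$. Hardy's inequality and \eqref{eta} then give
\[
\frac d{dt}(H_U\eta,\eta)=-2\ep^2\sum_Rb\cdot B_R+O(\ep^2X\cZ).
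\]
Estimating the sum in absolute value would lose a factor $\ep^{-1/2}$. Instead, we use \eqref{DR} and \eqref{BR} with the same $R$:
\[
-b\cdot B_R=D_R'\cdot B_R+O(R^{-1}X\cZ)=(D_R\cdot B_R)'+O(R^{-1/2}X\cZ).
\]
The errors are summable over dyadic $R$. Also $\ep^2\sum_R|D_R||B_R|\lesssim\ep X^2$. In view of \eqref{ctilde}, the functional
\[
\cF\coloneqq(H_U\eta,\eta)-2\ep^2\sum_RD_R\cdot B_R+\ep|\tilde c|^2
\]
thus satisfies
\begin{equation}\label{F}
|\cF|\lesssim X^2,\qquad|\cF'|\lesssim X\big(X/t+\|F\|_{\dot H^1}\big).
\end{equation}
We apply \eqref{coer} to the rescaled $\eta$, with $Z_j=i\chi(\cdot/R_0)\xi_j$. By \eqref{dec}, the pairings with $Z_j$ are $O(\ep^{1/2}X)$. By Proposition~\ref{prop:profile}(2), replacing $H_{[Q]}$ by $H_U$ costs $O(\delta)\|\eta\|_{\dot H^1}^2$. Using \eqref{ctilde} again, we conclude that
\begin{equation}\label{Fcoer}
X^2\le C\cF+C(\alpha_+^2+\alpha_-^2)
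\end{equation}
for some constant $C$.

\textbf{Step 3.} Let $A\coloneqq\sup t^{-n}X$ and $A_F\coloneqq\sup t^{1-n}\|F\|_{\dot H^1}$, so that $\cZ\le\la^{-2}t^n(A+A_F)$. Put
\[
a\coloneqq t_1^{-n}|\alpha_+(t_1)|+\ep(t_1)^{1/2}(A+A_F).
\]
If $n\ep(t_1)^2\le e_0/2$, then $(t'/t)^n\le\exp(\frac{e_0}2\int_t^{t'}\la^{-2})$ for $t\le t'\le t_1$. Integrating \eqref{alpha} backward from $t_1$, we get $|\alpha_+(t)|\lesssim at^n$.

Write $w(t_*)=\mu[Y_+]$. Then $X(t_*)\lesssim|\mu|$ and $\alpha_+(t_*)=\mu(iY_-,Y_+)+O(\ep^{1/2}|\mu|)$. Hence $|\mu|+X(t_*)\lesssim at_*^n$. Integrating \eqref{alpha} forward from $t_*$, we get $|\alpha_-(t)|\lesssim at^n$. Now \eqref{F} and \eqref{Fcoer} yield
\[
A^2\lesssim a^2+n^{-1}A(A+A_F).
\]
For $n$ large and $t_1$ small, we conclude that
\begin{equation}\label{A}
A+t_*^{-n}|\mu|\lesssim A_F+t_1^{-n}|\alpha_+(t_1)|.
\end{equation}

\textbf{Step 4.} We have $\|w\|_{\dot H^1}\lesssim\ep^{-1/2}X$ and, by Hardy's inequality,
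\[
\Big|\frac d{dt}\|w\|_{L^2}^2\Big|\lesssim\|w\|_{\dot H^1}^2+\|F\|_{L^2}\|w\|_{L^2}.
\]
Thus \eqref{A} controls $\|w\|_{H^1}$, up to a fixed power of $t$. We proceed by induction on $s$. Every derivative of $U$ is bounded by a power of $1/t$. For $|\beta|=s-1$, the commutator of $\partial^\beta$ with $N'(U)$ has order $s-2$, so $\|\cL\partial^\beta w\|_{H^1}\lesssim\|F\|_{H^s}+t^{-C_s}\|w\|_{H^{s-1}}$. It follows that
\begin{gather*}
\Big|\frac d{dt}(H_U\partial^\beta w,\partial^\beta w)\Big|\lesssim\|w\|_{H^s}\big(\|F\|_{H^s}+t^{-C_s}\|w\|_{H^{s-1}}\big),\\
\|\nabla\partial^\beta w\|_{L^2}^2\le(H_U\partial^\beta w,\partial^\beta w)+O(t^{-C_s}\|w\|_{H^{s-1}}^2).
\end{gather*}
Also $\|w(t_*)\|_{H^s}\lesssim t_*^{-C_s}|\mu|$. When $n$ exceeds the powers lost so far, integration from $t_*$ gives \eqref{linest}.
\end{proof}

\section{Construction of the blow-up solutions}\label{sec:proof}

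\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U$ be as in Section~\ref{sec:energy}, with $\delta<\delta^*/2$. The function $U+w$ solves \eqref{NLS} if and only if
\begin{equation}\label{w}
\cL w=-\Phi(U)-\cR(w),\qquad\cR(w)\coloneqq N(U+w)-N(U)-N'(U)w.
\end{equation}
For $\|w\|_{H^2},\|\tilde w\|_{H^2}\le1$ and $s\ge2$, the product estimates in Sobolev spaces give
\begin{equation}\label{R}
\begin{aligned}
\|\cR(w)\|_{H^s}&\lesssim t^{-C_s}\|w\|_{H^2}\|w\|_{H^s},\\
\|\cR(w)-\cR(\tilde w)\|_{H^2}&\lesssim t^{-C_2}(\|w\|_{H^2}+\|\tilde w\|_{H^2})\|w-\tilde w\|_{H^2}.
\end{aligned}
\end{equation}

\textbf{Step 1.} Fix $n\ge n_2$ with $n\ge2\ell_2+C_2+1$, and then a small $T>0$. For $0<t_*<T$, we solve \eqref{w} on $[t_*,T]$ with
\begin{equation}\label{bc}
w(t_*)\in\R[Y_+],\qquad\alpha_+(T)=0.
\end{equation}
For the linear equation $\cL w=F$ with $w(t_*)=\mu[Y_+]$, the map $\mu\mapsto\alpha_+(T)$ is affine. By \eqref{linest}, its linear part is injective. Thus the linear problem with \eqref{bc} has a unique solution. On the ball $\sup t^{\ell_2-n}\|w\|_{H^2}\le1$, the right side of \eqref{w} is $O(t^{n+1})$ in $H^2$. By \eqref{linest} and \eqref{R}, the solution map is a contraction of this ball if $T$ is small, independently of $t_*$. We denote its fixed point by $w_{t_*}$. Its value at $t_*$ is a Schwartz function, so $w_{t_*}$ is smooth with values in $\cS$.

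\textbf{Step 2.} We show that, uniformly for small $t_*$,
\begin{equation}\label{flat}
\|\jp x^jw_{t_*}(t)\|_{H^s}\lesssim_{j,s,\nu}t^\nu\qquad\text{for all }j,s,\nu\ge0.
\end{equation}
Suppose that $\|w_{t_*}\|_{H^2}\lesssim t^\nu$ for some $\nu\ge n-\ell_2$. The right side of \eqref{w} is then $O(t^{2\nu-C_2})$ in $H^2$. We apply \eqref{linest} with this exponent on $[t_*,t_1]$, where $t_1$ is small but independent of $t_*$. The boundary term is bounded, so $\|w_{t_*}\|_{H^2}\lesssim t^{2\nu-C_2-\ell_2}\le t^{\nu+1}$. Iterating, we obtain \eqref{flat} for $j=0$ and $s=2$.

For $s>2$, \eqref{R} now gives $\|\cR(w_{t_*})\|_{H^s}\lesssim t^{\ell_s+1}\|w_{t_*}\|_{H^s}$. This term is absorbed in \eqref{linest} when $t_1$ is small. On $[t_1,T]$ we use Gronwall's inequality. This proves \eqref{flat} for $j=0$.

Finally, we commute the equation with $\jp x^j$. The commutator with $\Delta$ is controlled by the weight $\jp x^{j-1}$ and one more derivative. All terms containing $U$ are supported in $|x|\le2$, and $\|\jp x^jN(w)\|_{H^s}\lesssim\|w\|_{H^s}^4\|\jp x^jw\|_{H^s}$. Thus \eqref{flat} follows by induction on $j$.

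\textbf{Step 3.} By \eqref{flat}, \eqref{w} and the Arzel\`a--Ascoli theorem, $w_{t_*}$ converges in $C_{\mathrm{loc}}((0,T];\cS)$ along a sequence $t_*\to0$. The limit $w$ satisfies \eqref{w} and \eqref{flat}. Hence $u\coloneqq U+w\in C^\infty((0,T];\cS)$ is a $1$-equivariant solution of \eqref{NLS}. Proposition~\ref{prop:profile}(3) gives $u-[Q]\to u^*$ in $H^1$ as $t\to0$, together with the stated properties of $u^*$. After decreasing $T$, we have $\|u-[Q]\|_{\dot H^1}\le2\delta<\delta^*$ on $(0,T]$. Since $u(t)$ has no limit in $\dot H^1$ as $t\to0$, it cannot be continued to $t=0$. Reversing time finishes the proof.
\end{proof}

\section{Higher winding numbers}\label{sec:no}

In this section $Q=Q_m$ with $m\ge2$, so that $|Q|+|\xi_j|+|\Lambda\xi_j|\lesssim\jp x^{-3}$. These functions belong to $L^{6/5}$.

\begin{proof}[Proof of Theorem~\ref{thm:no}]
Suppose that such a solution exists, and reverse time. Let $z$ be the solution of \eqref{NLS} with $z(0)=u^*$. For small $t_0$, it lies in $C([0,t_0];H^4_m)$, with $z_t\in C([0,t_0];H^2_m)$ and $iz_{tt}=H_zz_t$. Since $m\ge2$, Sobolev embedding gives
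\begin{equation}\label{zvan}
|z|\lesssim\min\{|x|^2,1\},\qquad|z_t|\lesssim\min\{|x|^{1/2},1\}.
\end{equation}
By the implicit function theorem, we may assume that $\la,\gamma$ are $C^1$ and that
\[
u=B+z+w,\qquad B\coloneqq Q_{\la,\gamma},\qquad(i(\xi_j)_{\la,\gamma},w)=0.
\]
We still have $\la\to0$ and $\|w\|_{\dot H^1}\to0$ as $t\to0$. Set
\[
D_0\coloneqq\|w\|_{\dot H^1}^2+\la^2,\qquad\alpha_\pm\coloneqq\la^{-2}(i(Y_\mp)_{\la,\gamma},w).
\]
Let $D(t)$, $a(t)$ and $\mu(t)$ be the suprema of $D_0$, $|\alpha_+|$ and $\la$ over $(0,t]$.

\textbf{Step 1.} We derive the modulation estimates. The remainder satisfies
\begin{equation}\label{w2}
iw_t=H_{B+z}w-\cR-I-iB_t,\qquad I\coloneqq N(B+z)-N(B)-N(z),
\end{equation}
with $\|\cR\|_{L^{6/5}}\lesssim\|w\|_{\dot H^1}^2$. By \eqref{zvan} and $|B|\lesssim\la^{5/2}(\la+|x|)^{-3}$,
\begin{equation}\label{I}
\big\||B|^4|z|+|B||z|^4\big\|_{L^{6/5}}\lesssim\la^2.
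\end{equation}
This bounds $I$, and in the same way $(H_{B+z}-H_B)\varphi_{\la,\gamma}$ for $\varphi=\xi_j,Y_\pm$. We differentiate $(i\varphi_{\la,\gamma},w)$ for these $\varphi$. Using Lemma~\ref{lem:spec} and $B_t=(\frac{\la'}\la\xi_1+\gamma'\xi_2)_{\la,\gamma}$, we obtain
\begin{equation}\label{mod}
|\la'/\la|+|\gamma'|+|\alpha_\pm'\mp e_0\la^{-2}\alpha_\pm|\lesssim\la^{-2}D_0.
\end{equation}
In particular $\|B_t\|_{L^{6/5}}\lesssim D_0$. Since $\alpha_-\to0$ as $t\to0$, we also get $|\alpha_-|\lesssim D$.

\textbf{Step 2.} We show that
\begin{equation}\label{D}
D\lesssim a^2+\mu^2.
\end{equation}
Conservation of energy and the limit $t\to0$ give $E(u)=E(Q)+E(z)$. By \eqref{I}, $E(B+z)=E(Q)+E(z)+O(\la^2)$. Moreover, $E'(B+z)=iz_t-I$. Expanding $E(u)$ in $w$, we find
\[
\tfrac12(H_{B+z}w,w)+\beta=O(\la^2+\|w\|_{\dot H^1}^3),\qquad\beta\coloneqq(iz_t,w).
\]
By conservation of mass, $w$ is bounded in $L^2$. Thus $w\rightharpoonup0$ in $L^2$, and $\beta\to0$ as $t\to0$. From \eqref{w2},
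\[
\beta'=\big(z_t,(N'(B+z)-N'(z))w+\cR+I+iB_t\big).
\]
By \eqref{zvan}, $\|(|B|^4+|B||z|^3)z_t\|_{L^{6/5}}\lesssim\la$. Hence $|\beta'|\lesssim D_0$ and $|\beta|\lesssim tD$. For fixed $R$, \eqref{w2} likewise gives $|\frac d{dt}\|\chi(\cdot/R)w\|_{L^2}^2|\lesssim_RD_0$, so that $\|\chi(\cdot/R)w\|_{L^2}^2\lesssim_RtD$.

Now $N'(B+z)-N'(B)-N'(z)\to0$ in $L^{3/2}$. Also, $N'(z)$ is bounded, and it is small in $L^{3/2}(|x|>R)$ when $R$ is large. Thus \eqref{coer}, with $Z_j=i\xi_j$, yields
\[
\|w\|_{\dot H^1}^2\lesssim\alpha_+^2+\alpha_-^2+\la^2+tD\lesssim a^2+\mu^2+D^2+tD.
\]
This proves \eqref{D} for $t_0$ small.

\textbf{Step 3.} We claim that $a\le K\mu^2$ near $t=0$, for a large constant $K$. Otherwise there are arbitrarily small times $t_1$ with $|\alpha_+(t_1)|=a(t_1)>K\mu(t_1)^2$. Consider the maximal interval $[t_1,t_2]\subset(0,t_0]$ on which $|\alpha_+|=a$ and $\mu^2\le2a/K$. There, \eqref{D} gives $D\lesssim a^2+a/K$. For $K$ large and $t_0$ small, \eqref{mod} implies
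\[
|\alpha_+|'\ge\tfrac12e_0\la^{-2}|\alpha_+|,\qquad|\la'/\la|\lesssim|\alpha_+|'.
\]
Thus $|\alpha_+|$ increases strictly, and $|\log(\la/\la(t_1))|\lesssim a(t_0)$, which is small. It follows that $\mu^2\le\frac32\mu(t_1)^2<\frac32a/K$ on $[t_1,t_2]$, and therefore $t_2=t_0$. But then $\la(t_0)\le2\la(t_1)$, which is false for small $t_1$. This proves the claim.

By the claim and \eqref{D}, $D\lesssim\mu^2$ near $t=0$. Then \eqref{mod} gives $|(\la^2)'|\lesssim\mu^2$. Integrating from $0$, we get $\mu(t)^2\lesssim t\mu(t)^2$, which is impossible for small $t$.
\end{proof}

\end{document}
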